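\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{question}[Th]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\par\nopagebreak\smallskip}

\begin{document}

\title{\bf Quasiisometries between uniformly contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.}
Let $M_1$, $M_2$ be uniformly contractible $n$-manifolds, $n\ge5$, of bounded geometry and finite asymptotic dimension. We prove that any quasiisometry $M_1\to M_2$ is a bounded perturbation of a bilipschitz homeomorphism, and that any bilipschitz embedding of a separated net of $M_1$ into $M_2$ extends to a bilipschitz homeomorphism. We show that this applies to all Hadamard manifolds with curvature bounded below, which answers two questions of Xie in dimensions $\ge5$. It also applies to the universal covers of closed aspherical manifolds whose fundamental groups have finite asymptotic dimension.}

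\medskip
\noindent{\small{\bf Mathematics Subject Classification (2020).} 53C23, 20F65, 57N65, 51F30.}

\medskip
\noindent{\small{\bf Key words.} Quasiisometry, bilipschitz extension, Hadamard manifold, bounded rigidity, asymptotic dimension.}

\section{Introduction}

The extension theorem of Tukia and V\"ais\"al\"a \cite{TV} for quasisymmetric maps has a geometric reading: in real hyperbolic space, a bounded perturbation turns any self quasiisometry into a bilipschitz homeomorphism. Xie \cite{X} reached the same conclusion for the universal covers of closed negatively curved manifolds of dimension $\ne4$. Both proofs build the homeomorphism from the boundary map, which need not exist once flats are present.

In Section 7 of \cite{X}, Xie asked whether the conclusion holds for all Hadamard manifolds of dimension $\ne4$ with curvature bounded below. He also asked the stronger question whether a bilipschitz embedding of a separated net always extends to a bilipschitz homeomorphism of the manifolds. For $\R^n$ the second question goes back to \cite{ATV}.

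We answer both questions in dimensions $\ge5$, by way of a theorem that makes no assumption on the sign of the curvature. A metric space is \emph{uniformly contractible} if for each $r$ there is $R$ such that every ball $B(x,r)$ contracts in $B(x,R)$. Manifolds of \emph{bounded geometry} are defined in Section \ref{s2}. They include the complete Riemannian manifolds with bounded sectional curvature and positive injectivity radius.

\begin{Th}\label{main}
Let $M_1$, $M_2$ be uniformly contractible $n$-manifolds of bounded geometry, $n\ge5$, and suppose that $M_2$ has finite asymptotic dimension.
\begin{enumerate}
\item[(1)] Every quasiisometry $M_1\to M_2$ is at finite distance from a bilipschitz homeomorphism.
\item[(2)] Every bilipschitz embedding of a separated net of $M_1$ into $M_2$ extends to a bilipschitz homeomorphism of $M_1$ onto $M_2$.
\end{enumerate}
\end{Th}

\begin{Th}\label{had}
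Statements (1) and (2) hold for any two Hadamard $n$-manifolds, $n\ge5$, whose sectional curvatures are bounded below.
\end{Th}

The assumption $n\ge5$ comes from surgery theory. Dimensions $2$ and $3$, which Xie's questions also allow, are not treated here. Uniform contractibility alone is not enough: Dranishnikov, Ferry and Weinberger \cite{DFW} found a quasiisometry between uniformly contractible Riemannian manifolds which is far from every homeomorphism.

\begin{Cor}\label{cor}
Let $n\ge5$. Statements (1) and (2) hold in the following cases.
\begin{enumerate}
\item[(a)] $M_1$, $M_2$ are the universal covers of closed aspherical Riemannian $n$-manifolds whose fundamental groups have finite asymptotic dimension.
\item[(b)] $M_1$, $M_2$ are contractible homogeneous Riemannian $n$-manifolds, for instance simply connected solvable Lie groups with left invariant metrics.
\end{enumerate}
In particular, two such spaces are quasiisometric if and only if they are bilipschitz homeomorphic. If the groups in (a) are hyperbolic, then every quasisymmetric homeomorphism $\partial M_1\to\partial M_2$ is the boundary map of a bilipschitz homeomorphism.
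\end{Cor}

The closest earlier results, besides \cite{TV} and \cite{X}, are these. Attie \cite{A1,A2} developed a surgery theory for manifolds of bounded geometry and used it to treat the case $M_2=\R^n$, $n\ge5$; see \cite[Theorem 1.2]{A2}. Dymond and Kalu\v za \cite{DK1} proved (2) for the Euclidean plane. The bounded rigidity theorem of Guentner, Tessera and Yu \cite{GTY} gives, in the setting of (1), a homeomorphism at finite distance from the quasiisometry. That homeomorphism comes with no modulus of continuity, so the uniform approximation argument of \cite{TV2,X} does not apply to it.

Our proof of Theorem \ref{main} starts from \cite{GTY} and has two steps. First we make bounded rigidity relative. We blow up the metric over the region where a homeomorphism is already given, so that bounded errors become small errors there. This is related to the use of open cones in controlled topology \cite{FP}. Then we extend over the pieces of a cover, one color at a time as in \cite{TV2,X}. The pieces pose only finitely many different extension problems, and we use the same solution each time a problem recurs. This is the source of the bilipschitz bound.

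For Theorem \ref{had} we also need to know that the manifolds have finite asymptotic dimension. The literature covers pinched negative curvature and homogeneous spaces \cite{LS}, and dimension at most $3$ \cite{JL,PS}. We therefore include a proof (Proposition \ref{asdim}). It adapts the argument by which Adams and Ballmann \cite{AB} find flats for amenable groups, and the greedy construction of long thin covers of Kasprowski and R\"uping \cite{KR}.

Section \ref{s2} collects definitions and the results we quote. Theorem \ref{main} is proved in Sections \ref{s3} and \ref{s4}. Sections \ref{s5}--\ref{s7} deal with Hadamard manifolds and end with the proofs of Theorem \ref{had} and Corollary \ref{cor}. Section \ref{s8} lists some questions.

\section{Preliminaries}\label{s2}

\head{Maps and neighborhoods}

We write $B(x,r)$ and $N_r(A)$ for open balls and neighborhoods, and add a bar for closed ones. For an open subset $U$ of $X$, put $U^{-r}=\{x:d(x,X\setminus U)\ge r\}$. For two maps, $d(f,g)$ is the supremum of $d(f(x),g(x))$ over their common domain. A map has \emph{bounded displacement} if it is at finite distance from the inclusion. A \emph{LIP embedding} is an injective, locally bilipschitz map. A set is \emph{$a$-separated} if distinct points of it are at distance $\ge a$. A \emph{separated net} in $X$ is a set $A$ which is $a$-separated and satisfies $N_b(A)=X$, for some $a,b>0$.

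\head{Manifolds of bounded geometry}

Take a connected combinatorial $n$-manifold without boundary whose vertex degrees are bounded. Give it the path metric in which the simplices are regular with unit edges. A \emph{manifold of bounded geometry} is a metric space bilipschitz homeomorphic to one of these. Complete Riemannian manifolds with bounded sectional curvature and positive injectivity radius are examples \cite{A1,Bo}. In Sections \ref{s2}--\ref{s4} the manifolds $M_1,M_2$ are as in Theorem \ref{main} and carry such simplicial metrics.

There are only finitely many isomorphism types of subcomplexes of a given diameter. This has two consequences. First, simplicial isomorphisms between subcomplexes of bounded diameter are uniformly bilipschitz for the ambient metrics. Second, there are $\epsilon_0>0$ and $\lambda\ge1$ such that every ball of radius $\epsilon_0$ is $\lambda$-bilipschitz to an open subset of $\R^n$. The \emph{carrier} of a set is the smallest subcomplex containing it.

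Let $P$ be a finite dimensional, locally finite polyhedron with a compatible metric, and let $Y$ be uniformly contractible. Subdividing $P$ into simplices of diameter $\le1$ and inducting on skeleta gives two standard facts. A quasiisometric embedding $P\to Y$ which is continuous on a subcomplex is at finite distance from a continuous one that agrees with it on the subcomplex. Two continuous ones at finite distance are joined by a homotopy with uniformly bounded tracks. Hence a continuous quasiisometry between two uniformly contractible polyhedra of this kind is a \emph{bounded homotopy equivalence}: it has a continuous inverse up to such homotopies.

\begin{Le}\label{onto}
Every quasiisometric embedding $F:M_1\to M_2$ is a quasiisometry. If $F$ is continuous, it is onto.
\end{Le}

\begin{proof}
We may assume $F$ is continuous. Let $P$ be the carrier of its image. There is a continuous coarse inverse $G:P\to M_1$, and $GF$ is properly homotopic to the identity. So $P$ carries a nonzero locally finite $n$-cycle mod $2$, which forces $P=M_2$. Thus $F$ is a quasiisometry, hence a proper homotopy equivalence, hence onto.
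\end{proof}

\head{Asymptotic dimension}

A metric space $X$ has \emph{finite asymptotic dimension} if there is $q$ such that, for every $s$, it is covered by $q$ families of uniformly bounded sets, with distinct members of one family at distance $>s$. This is a quasiisometry invariant.

Call $Z\subset X$ \emph{$(s,\kappa)$-thin} if some map $c:Z\to X$ of bounded displacement takes at most $\kappa$ values on each subset of diameter $\le s$. By the description of asymptotic dimension in terms of multiplicities of covers \cite{BD}, $X$ has finite asymptotic dimension if and only if there is $\kappa$ such that $X$ is $(s,\kappa)$-thin for all $s$. The union of an $(s,\kappa)$-thin set and an $(s,\kappa')$-thin set is $(s,\kappa+\kappa')$-thin.

\head{Three theorems from topology}

The first is a special case of the Bounded Rigidity Theorem of \cite{GTY}. That theorem assumes finite decomposition complexity, which follows from finite asymptotic dimension \cite{GTY2}.

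\begin{Th}[Guentner--Tessera--Yu]\label{gty}
Let $X_1,X_2$ be $n$-manifolds, $n\ge5$, with compatible proper metrics. Assume that they are uniformly contractible and of finite asymptotic dimension. Assume also that, for some $r$, every ball of radius $R$ is covered by a number of $r$-balls that depends only on $R$. Then every bounded homotopy equivalence $X_1\to X_2$ is at finite distance from a homeomorphism.
\end{Th}

\begin{Th}[Edwards--Kirby {\cite[Theorem 5.1]{EK}}]\label{ek}
Let $U$ be a connected, relatively compact open subset of a metric manifold $M$. Let $C\subset U$ be compact, and let $V$ be a neighborhood of a closed set $D\subset M$. For each $\epsilon>0$ there is $\delta>0$ with the following property. If an embedding $g:U\to M$ moves points less than $\delta$ and is the identity on $U\cap V$, then there is a compactly supported homeomorphism $\psi$ of $U$, moving points less than $\epsilon$, such that $g\psi$ is the identity on $C\cup(D\cap U)$.
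\end{Th}

In \cite{EK} the conclusion concerns an embedding $g'$ which agrees with $g$ outside a fixed compact subset of $U$; we have put $\psi=g^{-1}g'$.

\begin{Th}[Sullivan \cite{S}; see {\cite[Section 4]{TV2}}]\label{sul}
Let $h$ be a homeomorphism between Lipschitz $n$-manifolds without boundary, $n\ne4$, which is locally bilipschitz near a closed set $C$. Then there is a LIP homeomorphism $h'$ with $d(h,h')\le1$ and $h'=h$ on $C$.
\end{Th}

\head{Hadamard manifolds and their limits}

Let $H$ be a Hadamard $n$-manifold with curvature $-1\le K\le0$. By Rauch comparison,
\begin{equation}\label{exp}
|v-w|\le d(\exp_pv,\exp_pw)\le\frac{\sinh r}{r}\,|v-w|\qquad(|v|,|w|\le r).
\end{equation}
We write $\log_p$ for the inverse of $\exp_p$.

We shall use pointed ultralimits of $H$, and ultralimits of those. Such a space $X$ is proper and CAT(0). By \eqref{exp}, the exponential maps at points $p_k\to p$ converge, uniformly on compact sets, to a homeomorphism $\exp_p$ from a Euclidean $n$-space $T_p$ onto $X$. It satisfies \eqref{exp} and sends rays from $0$ to unit speed geodesic rays. So angles at $p$ are the Euclidean angles in $T_p$, and $\log_p$ is isometric on every flat convex set containing $p$.

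A \emph{$j$-flat} is a subset isometric to $\R^j$. Two flats are \emph{parallel} if their Hausdorff distance is finite. The flats parallel to a given $j$-flat fill a closed convex set which splits as $\R^j\times Y$, and they are the sets $\R^j\times\{y\}$. See \cite[II.2]{BH}.

Let $\beta$ be a convex Lipschitz function on a complete CAT(0) space and let $T>0$. The function $\beta+d(\cdot,p)^2/(2T)$ has a unique minimum point $J_\beta(p)$. We have
\begin{align}
d(J_\beta(p),J_{\beta'}(p'))&\le d(p,p')+T\,\mathrm{Lip}(\beta-\beta'),\label{J1}\\
\beta(J_\beta(p))-\beta(q)&\le d(p,J_\beta(p))\,d(J_\beta(p),q)/T\quad\text{for all }q.\label{J2}
\end{align}
Indeed, $J_\beta$ is $1$-Lipschitz \cite[Section 2.2]{Ba}. The minimized function exceeds its minimum at $q$ by at least $d(q,J_\beta(p))^2/(2T)$, and adding this inequality for $\beta$ and for $\beta'$ gives \eqref{J1} when $p=p'$. Inequality \eqref{J2} follows by moving $J_\beta(p)$ slightly toward $q$.

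\section{Extending embeddings}\label{s3}

Fix a quasiisometry $f:M_1\to M_2$. In this section we show that an embedding close to $f$ extends to a homeomorphism, once its domain has been shrunk by a bounded amount. We need a uniform version of Theorem \ref{ek}.

\begin{Le}\label{uek}
There is $\delta>0$ with the following property. If $O\subset M_2$ is open and an embedding $g:O\to M_2$ moves points less than $\delta$, then there is a homeomorphism $\Psi$ of $M_2$, moving points at most $1$, such that $\Psi g$ is the identity on $O^{-3}$.
\end{Le}

\begin{proof}
Color the $n$-simplices of $M_2$ with colors $1,\dots,q$ so that simplices at distance $\le2$ have different colors. Consider only those which meet $O^{-2}$, and let $A_i$ be the union of those of color $\le i$. We construct homeomorphisms $\Psi_i$, supported in $O$ and moving points less than $\delta_i/2$, such that $g_i=g\Psi_1\cdots\Psi_i$ moves points less than $\delta_i$ and is the identity on $N_{1/(i+1)}(A_i)$.

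For each simplex $\sigma$ of color $i$, apply Theorem \ref{ek} to $g_{i-1}$ with
$$U=N_1(\sigma),\quad C=\bar N_{1/(i+1)}(\sigma),\quad D=\bar N_{1/(i+1)}(A_{i-1}),\quad V=N_{1/i}(A_{i-1}),$$
and $\epsilon=\delta_i/2$. The sets $U$ are disjoint and lie in $O$, so the resulting homeomorphisms combine to give $\Psi_i$. Near $\sigma$, the triple $(M_2,\sigma,A_{i-1})$ has one of finitely many combinatorial types. Hence a single number $\delta_{i-1}\le\delta_i/2$, independent of $O$ and $g$, works for all $\sigma$. Starting from $\delta_q=1/q$, this determines $\delta=\delta_0$.

Put $\Psi=\Psi_1\cdots\Psi_q$. If $y\in O^{-3}$, then $\Psi^{-1}(y)\in O^{-2}\subset A_q$, so $g(y)=\Psi^{-1}(y)$.
\end{proof}

\begin{Prop}\label{ext}
Let $U\subset M_1$ be open and let $e:U\to M_2$ be a LIP embedding with $d(e,f)<\infty$. Then there are $\rho>0$ and a LIP homeomorphism $h:M_1\to M_2$ such that $d(h,f)<\infty$ and $h=e$ on $U^{-\rho}$.
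\end{Prop}

\begin{proof}
If $U=M_1$, take $h=e$ and use Lemma \ref{onto}. Otherwise let $F:M_1\to M_2$ be a continuous map at finite distance from $f$ which equals $e$ on all simplices contained in $U$. Then $F=e$ on $U_1=\{x:d(x,M_1\setminus U)>1\}$. The set $W=F(M_1\setminus U_1)$ is closed and nonempty. Since $F$ is onto, it restricts to a homeomorphism $F^{-1}(M_2\setminus W)\to M_2\setminus W$.

Put $\Lambda=1+d(\cdot,W)$, and let $d'$ be the path metric on $M_2$ with length element $\Lambda\,ds$. Since $\Lambda$ is $1$-Lipschitz and $\Lambda\ge1$,
\begin{gather}
d(y,z)\le d'(y,z)\le\bigl(\Lambda(y)+d(y,z)\bigr)\,d(y,z),\label{near}\\
\tfrac12\Lambda(y)\,d\le d'\le2\Lambda(y)\,d\quad\text{on }B(y,1/8).\label{far}
\end{gather}
In particular the $d'$-balls satisfy
\begin{equation}\label{ball}
B'(y,r)\subset B\bigl(y,2r/\Lambda(y)\bigr)\quad\text{if }\Lambda(y)>16r.
\end{equation}
On $M_1$ put $d''(x,x')=d(x,x')+d'(F(x),F(x'))$. The metrics $d'$ and $d''$ are proper and induce the original topologies, and $F:(M_1,d'')\to(M_2,d')$ is a quasiisometry.

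We check the hypotheses of Theorem \ref{gty} for these metrics. Fix $r\ge1$. By \eqref{far} and \eqref{ball} there is $\Lambda_r$ such that, whenever $\Lambda(y)\ge\Lambda_r$, the ball $B'(y,4\lambda^2r)$ misses $W$ and is $2\lambda$-bilipschitz, for $d'$, to an open subset of $\R^n$. Call such points $y$ \emph{far} and the others \emph{near}. By \eqref{near}, $d$ and $d'$ are uniformly bilipschitz equivalent on the $d$-balls of any fixed radius about near points. Treating near and far centers separately, we see that $B'(y,r)$ is covered by boundedly many $d'$-balls of radius $1$.

If $y$ is far, then $B'(y,r)$ contracts in $B'(y,4\lambda^2r)$, and $F^{-1}$ lifts this contraction to $M_1$. If $y$ is near, then $B'(y,r)$ and its preimage have bounded $d$-diameter. They contract in sets of bounded $d$-diameter, and by \eqref{near} these sets have bounded diameter in the new metrics. So both new metrics are uniformly contractible.

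Let $\kappa$ be such that $(M_2,d)$ is $(s,\kappa)$-thin for all $s$. By \eqref{near} the set of near points is $(r,\kappa)$-thin for $d'$, by the same map $c$. In the set of far points choose a maximal $r$-separated subset for $d'$, and send each far point to a point of this subset within distance $r$. Packing in $\R^n$ shows that the set of far points is $(r,\kappa')$-thin, with $\kappa'$ depending only on $n$ and $\lambda$. Hence $(M_2,d')$ has finite asymptotic dimension. This property and the covering property pass to $(M_1,d'')$ by quasiisometry.

Thus $F$ is a bounded homotopy equivalence for the new metrics, and Theorem \ref{gty} gives a homeomorphism $h_1:M_1\to M_2$ and a number $D$ with $d'(h_1,F)<D$. Let $O=\{\Lambda>t\}$, where $t>\max\{1,16D,2D/\delta\}$. By \eqref{ball}, the embedding $g=h_1F^{-1}:O\to M_2$ moves points less than $\delta$ in the original metric. Let $\Psi$ be given by Lemma \ref{uek}. Then $\Psi h_1$ is at finite distance from $f$, and it equals $e$ on the open set $F^{-1}\{\Lambda>t+3\}$. This set contains $U^{-\rho}$ for large $\rho$, because $F$ is a quasiisometry for the original metrics. Now apply Theorem \ref{sul} to $\Psi h_1$ and $U^{-\rho}$.
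\end{proof}

The constants in Proposition \ref{ext} depend on $U$ and $e$. Away from a bounded set this dependence can be removed.

\begin{Prop}\label{uext}
For each $C\ge0$ there are $\rho\ge C$ and a bounded set $Q\subset M_1$ with the following property. Let $U\subset M_1$ be open, let $e:U\to M_2$ be a LIP embedding with $d(e,f)\le C$, and let $B\subset M_1\setminus Q$ be bounded. Then there is a LIP homeomorphism $h:M_1\to M_2$ with $d(h,f)\le\rho$ and $h=e$ on $B\cap U^{-\rho}$.
\end{Prop}

\begin{proof}
Choose $D>0$ so that $d(x,y)>D$ implies $d(f(x),f(y))>2C$. Suppose the statement fails. Since $Q$ may be any bounded set, we can choose counterexamples $(U_k,e_k,B_k)$ for $\rho=k$, for all integers $k>C$, such that the sets $N_k(B_k)$ are at mutual distance $>D$. The restrictions of the $e_k$ combine to a LIP embedding $e$ of
$$U=\bigcup_k\bigl(U_k\cap N_k(B_k)\bigr).$$
Let $\rho$ and $h$ be given by Proposition \ref{ext}. Since $B_k\cap U_k^{-k}\subset U^{-k}$, the map $h$ solves the $k$-th problem as soon as $k\ge\max\{\rho,d(h,f)\}$. This is a contradiction.
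\end{proof}

\section{Constructing the bilipschitz map}\label{s4}

Let $K\subset M_1$ be a subcomplex and $e:K\to M_2$ a LIP embedding. For each simplex $\sigma\subset K$, regard $e|_\sigma$ as a map from $\sigma$ to the carrier of $e(\sigma)$. We say that $e$ has \emph{finite type} if there are only finitely many such maps, up to simplicial isomorphisms of source and target.

\begin{Le}\label{ft}
A LIP homeomorphism $h:M_1\to M_2$ of finite type is bilipschitz.
\end{Le}

\begin{proof}
Each $h|_\sigma$ is bilipschitz by compactness. By finite type, one constant $L$ works for all $\sigma$. The simplices containing a point $x$ cover a neighborhood of it, so $d(x,y)/L\le d(h(x),h(y))\le L\,d(x,y)$ for all $y$ near $x$. Since $h$ is a homeomorphism of geodesic spaces, it is $L$-bilipschitz.
\end{proof}

\head{Proof of Theorem \ref{main} (1)}

For $A\subset M_1$, let $A^r$ be the union of the simplices at distance $\le r$ from $A$. Thus $\bar N_r(A)\subset A^r\subset\bar N_{r+1}(A)$. Let $q$ be the number of families in the definition of finite asymptotic dimension for $M_1$, and let $b$ bound the diameters of the $f$-images of simplices.

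All constants are fixed before the cover is chosen. Put $C_0=0$. For $i=1,\dots,q$, let $\rho_i,Q_i$ be given by Proposition \ref{uext} for $C=C_{i-1}$, and put $C_i=\rho_i+b+1$. Put $r_q=1$ and $r_{i-1}=r_i+\rho_i+1$. Choose $D\ge1$ so that $d(x,y)>D$ implies $d(f(x),f(y))>2C_q$, and let $s=r_0+D+2$.

Cover $M_1$ by families $\mathcal B_1,\dots,\mathcal B_q$ of uniformly bounded sets, with distinct members of one family at distance $>2s$. Discard the members at distance $\le s$ from $Q_1\cup\dots\cup Q_q$. The union of the discarded sets is bounded. Let $A_i$ be the union of the remaining members of $\mathcal B_1,\dots,\mathcal B_i$. We prove the following by induction on $i$.

\medskip\noindent
{\bf Statement $S(i)$:} \emph{there is a LIP embedding $e_i:A_i^{r_i}\to M_2$ of finite type with $d(e_i,f)\le C_i$.}
\medskip

For $i=0$ the domain is empty. Assume $S(i-1)$, and put $K=A_{i-1}^{r_i}$ and $U=N_{r_{i-1}}(A_{i-1})$. Then $e_{i-1}$ is defined on $U$, and $K\subset U^{-\rho_i}$. For $B\in\mathcal B_i$ let $L_B=B^{r_i+D+1}$. These subcomplexes are disjoint and miss $Q_i$. Proposition \ref{uext} gives LIP embeddings $h_B:L_B\to M_2$ with
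$$d(h_B,f)\le\rho_i,\qquad h_B=e_{i-1}\ \text{ on }K\cap L_B.$$
Let $L'_B$ be the carrier of $h_B(L_B)$. Attach to $B$ the following data:
\begin{itemize}
\item the complexes $K\cap L_B\subset L_B$ and $L'_B$;
\item the map $e_{i-1}:K\cap L_B\to L'_B$;
\item for each simplex $\sigma\subset L_B$, the carrier of $h_B(\sigma)$, as a subcomplex of $L'_B$.
\end{itemize}
The complexes $L_B,L'_B$ have uniformly bounded diameter, and $e_{i-1}$ has finite type. So these data fall into finitely many classes up to simplicial isomorphism. Choose one representative in each class. If $B_0$ represents the class of $B$, let $\phi:L_B\to L_{B_0}$ and $\psi:L'_{B_0}\to L'_B$ be isomorphisms matching the data, and put
$$\hat h_B=\psi\circ h_{B_0}\circ\phi.$$
This is a LIP embedding which equals $e_{i-1}$ on $K\cap L_B$. It maps each simplex $\sigma$ into the carrier of $h_B(\sigma)$, so $d(\hat h_B,f)\le\rho_i+b+1=C_i$.

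The complex $A_i^{r_i}$ is the union of $K$ and the complexes $B^{r_i}$, $B\in\mathcal B_i$. Define $e_i=e_{i-1}$ on $K$ and $e_i=\hat h_B$ on $B^{r_i}$. Then $d(e_i,f)\le C_i$. If $x\in B^{r_i}$, then $\bar B(x,D)\subset L_B$, so $e_i=\hat h_B$ at all points of the domain within distance $D$ of $x$. Two points with the same image are at distance $\le D$. It follows that $e_i$ is injective and locally bilipschitz. It has finite type, because only finitely many maps $h_{B_0}$ were used. This proves $S(i)$.

The map $e_q$ is defined outside a bounded set. By Proposition \ref{ext}, there is a LIP homeomorphism $h:M_1\to M_2$ with $d(h,f)<\infty$ which agrees with $e_q$ on all but finitely many simplices. It has finite type, so it is bilipschitz by Lemma \ref{ft}. \qed

\medskip
To prove (2) we move points one at a time. Tools of this kind for nets in $\R^n$ are developed in \cite{DK2}.

\begin{Le}\label{push}
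Let $(x_i)$ and $(y_i)$ be two $a$-separated families of distinct points of $M_2$ with $\sup_i d(x_i,y_i)<\infty$. Then some bilipschitz homeomorphism of $M_2$ takes $x_i$ to $y_i$ for all $i$.
\end{Le}

\begin{proof}
On a geodesic issuing from $x_i$, consider the points at distance $a/8$ and $a/4$ from $x_i$. One of them, call it $z_i$, is at distance $\ge a/16$ from every $y_l$. It suffices to move $(x_i)$ to $(z_i)$ and then $(z_i)$ to $(y_i)$. So, after decreasing $a$, we may assume that all the points $x_i,y_l$ are distinct and form an $a$-separated set.

Join $x_i$ to $y_i$ by a geodesic. Using the $\lambda$-bilipschitz charts, divert it along small spheres around the points $x_l,y_l$ with $l\ne i$. This gives a path of bounded length at distance $\ge a'$ from those points, with $a'>0$ independent of $i$. Divide the path into a bounded number of steps which are much shorter than $a'$ and $\epsilon_0$. In a chart, each step is performed by a uniformly bilipschitz homeomorphism supported in the $a'$-ball about its initial point. The composition $G_i$ takes $x_i$ to $y_i$ and fixes $x_l,y_l$ for $l\ne i$. It is uniformly bilipschitz and supported in a ball of bounded radius about $x_i$.

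Color the indices with finitely many colors so that balls of the same color are disjoint. The maps $G_i$ of one color combine to a bilipschitz homeomorphism. Compose these over all colors.
\end{proof}

\head{Proof of Theorem \ref{main} (2)}

Let $f:A\to M_2$ be a bilipschitz embedding of a separated net. Composing with a nearest point map $M_1\to A$ extends $f$ to a quasiisometric embedding of $M_1$, which is a quasiisometry by Lemma \ref{onto}. Let $h$ be given by (1). Lemma \ref{push} gives a bilipschitz homeomorphism $G$ of $M_2$ with $G(h(x))=f(x)$ for all $x\in A$. Then $Gh$ is the required extension. \qed

\section{Slowly varying measures}\label{s5}

From now on $H$ is a Hadamard $n$-manifold with $-1\le K\le0$; here $n$ is arbitrary. This section and the next two prove the following.

\begin{Prop}\label{asdim}
$H$ has finite asymptotic dimension.
\end{Prop}

The first step is a form of Yu's property A \cite{Y}. We run a random walk from a fixed point toward $x$. At distance $r$, the directions to two nearby targets differ by $O(1/r)$. These errors are not summable, but their squares are, and as in Kakutani's theorem \cite{K} it is the squares that matter. We write $\|\cdot\|$ for the total variation norm.

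\begin{Le}\label{meas}
There is $c=c(n)$ such that for each $R\ge3$ there are probability measures $\mu_x$, $x\in H$, supported in $\bar B(x,2R)$, with $\|\mu_x-\mu_y\|\le c\,R^{-1/2}d(x,y)$.
\end{Le}

\begin{proof}
Fix $o\in H$ and a smooth radial function $\phi\ge0$ on $\R^n$, supported in the ball of radius $1/4$, with $\int\phi^2=1$. Let $v_x(p)$ be the unit vector at $p$ pointing to $x$, and put
$$\alpha_x(p)=\frac\pi2\min\bigl\{1,\max\{0,\,2-d(p,x)/R\}\bigr\}.$$
The walk with target $x$ is defined as follows. At $p$ it stops with probability $\sin^2\alpha_x(p)$. Otherwise it jumps to $\exp_pw$, where $w$ has density $\phi(w-v_x(p))^2$. A jump can occur only if $d(p,x)>R$. By \eqref{exp} it lands within $1/2$ of $\exp_pv_x(p)$, so it reduces the distance to $x$ by at least $1/2$. Hence the walk stops, and it does so in $B(x,2R)$. Let $\mu_x$ be the law of the stopping point of the walk started at $o$.

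By subdividing the geodesic $xy$, it suffices to treat the case $t=d(x,y)\le1$. Let $P_x,P_y$ be the laws of the entire trajectories of the two walks started at $p$, and let $a(p)=\int\sqrt{dP_x\,dP_y}$. By the Cauchy--Schwarz inequality, $\|\mu_x-\mu_y\|^2\le8(1-a(o))$.

Put $r=d(p,x)$. If $r\le R-1$, both walks stop at once and $a(p)=1$. If $r>R-1$, then
$$a(p)=\sin\alpha_x\sin\alpha_y+\cos\alpha_x\cos\alpha_y\int\phi(w-v_x)\,\phi(w-v_y)\,a(\exp_pw)\,dw.$$
We have $1-\cos(\alpha_x-\alpha_y)\le\frac12|\alpha_x-\alpha_y|^2$ and
$$1-\int\phi(w-v_x)\phi(w-v_y)\,dw\le\tfrac12\|\nabla\phi\|_2^2\,|v_x-v_y|^2.$$
Since $\log_p$ is $1$-Lipschitz, $|v_x-v_y|\le2t/r$. The difference $|\alpha_x-\alpha_y|$ is at most $\pi t/(2R)$ and vanishes for $r\ge3R$, so it is at most $5t/r$. Therefore
$$1-a(p)\le c_1\frac{t^2}{r^2}+\sup\{1-a(p'):d(p',x)\le r-1/2\},$$
where $c_1=c_1(n)$. Iterating gives
$$1-a(o)\le c_1t^2\sum_{i\ge0}(R-1+i/2)^{-2}\le c_2\,t^2/R.\qedhere$$
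\end{proof}

\section{Finding flats}\label{s6}

Fix a maximal $1$-separated set $\Gamma\subset H$. The number of its points in a ball is bounded in terms of $n$ and the radius. We want to move the points of $\Gamma$ a bounded distance so that each large ball is sent close to a flat. We may first split $\Gamma$ into a number of subsets that depends only on $n$.

A \emph{$j$-plane} is a pair $\theta=(p,W)$, where $W\subset T_pH$ is a $j$-dimensional subspace. We call $p$ its \emph{base point} and put $|\theta|=\exp_pW$.

\begin{Def}
A \emph{$j$-field of quality $m$} on $Z\subset\Gamma$ assigns to each $x\in Z$ a $j$-plane $\theta_x=(u(x),W_x)$, such that $u$ has bounded displacement and the following hold for all $x,y\in Z$ with $d(x,y)\le m$:
\begin{enumerate}
\item[(F1)] $d(u(x),u(y))\le d(x,y)+1/m$;
\item[(F2)] $d(\exp_{u(x)}w,\exp_{u(x)}w')\le|w-w'|+1/m$ for all $w,w'\in W_x$ of norm $\le m$;
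\item[(F3)] each point of $|\theta_x|\cap\bar B(u(x),m)$ is within $d(x,y)+1/m$ of $|\theta_y|$.
\end{enumerate}
The field is \emph{tight} if (F3) holds with $1/m$ in place of $d(x,y)+1/m$.
\end{Def}

So the planes of a field are nearly flat and locally nearly parallel, and those of a tight field are locally nearly equal.

\begin{Prop}\label{flat}
For all $j$ and $m$ there is $m'$ with the following property. If $Z\subset\Gamma$ carries a $j$-field of quality $m'$, then $Z$ is a union of at most $(n+2)^2$ subsets, each carrying a field of quality $m$ which is either tight or of dimension $>j$.
\end{Prop}

\head{The construction}

Let $\theta_x=(u(x),W_x)$ be a $j$-field on $Z$, and let $k\ge n+1$ be an integer. Put $r_{n+1}=k$. For $i=n,n-1,\dots,0$ put $T_i=kr_{i+1}^2$, and choose probability measures $\mu^i_x$ on $Z$, for $x\in Z$, with
\begin{equation}\label{slow}
\|\mu^i_x-\mu^i_y\|\le\frac{d(x,y)}{kT_i},\qquad\operatorname{supp}\mu^i_x\subset\bar B(x,R_i).
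\end{equation}
Then put $r_i=r_{i+1}+R_i$. Such measures are obtained from Lemma \ref{meas} by pushing forward under a Borel nearest point map $H\to Z$. The numbers $T_i,R_i,r_i$ depend only on $n$, $k$ and $i$.

For a positive semidefinite operator $Q$, let $[Q]_l$ be an $l$-dimensional subspace spanned by eigenvectors for its $l$ largest eigenvalues. For a vector $v$ put $\Pi(v)=v\otimes v/(1+|v|^2)$. Choose an orthonormal basis $e_1,\dots,e_j$ of $W_x$, and for $p\in H$ define an operator on $T_pH$ by
$$Q_x(p)=\sum_{a=1}^jw_a\otimes w_a,\qquad w_a=\log_p(\exp_{u(x)}e_a)-\log_pu(x).$$
It serves to transport $W_x$ to $p$.

We define planes $\theta^i_x$ with base points $u_i(x)$ for $0\le i\le n+1$, starting from $\theta^0_x=\theta_x$. Let $q^i_{xz}$ be a point of $|\theta^i_z|$ nearest to $u_i(x)$, and put
$$\beta^i_x(p)=\sum_z\mu^i_x(z)\sqrt{1+d(p,q^i_{xz})^2}.$$
This function is convex and $1$-Lipschitz. Let $u_{i+1}(x)$ be the minimum point of $\beta^i_x+d(\cdot,u_i(x))^2/(2T_i)$, and let $\theta^{i+1}_x=(p,[Q_x(p)]_j)$ with $p=u_{i+1}(x)$. Each $u_i$ has bounded displacement, since $d(u_i,u_{i+1})\le2T_i$.

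The \emph{candidates} are the following assignments of planes to the points $x\in Z$.
\begin{enumerate}
\item[(a)] The plane $\theta^{n+1}_x$.
\item[(b)] For each $0\le i\le n$, if $j<n$: the plane $\bigl(p,\,[Q_x(p)+\Pi(\log_pu_{i+1}(x))]_{j+1}\bigr)$, where $p$ is the midpoint of $u_i(x)$ and $u_{i+1}(x)$.
\item[(c)] For each $0\le l\le n$ and $j<j'\le n$: the plane
$$\Bigl(p,\ \bigl[Q_x(p)+\textstyle\sum_z\mu^l_x(z)\,\Pi(\log_pq^l_{xz})\bigr]_{j'}\Bigr),\qquad p=u_{n+1}(x).$$
\end{enumerate}
There are at most $(n+2)^2$ candidates. A candidate \emph{serves} $x$ if it satisfies (F1)--(F3) for this $x$ and all $y\in Z\cap\bar B(x,m)$, in the tight form in case (a). On the set of points it serves, a candidate is a field of the kind required. It remains to find $k$ and $m'$ for which every point is served.

\head{Passing to a product}

Suppose there are no such $k,m'$. For each pair $k,m'$ choose a set $Z$, a $j$-field of quality $m'$ on it, and a point $x\in Z$ that is not served. We take an ultralimit as $m'\to\infty$, and then one as $k\to\infty$. Since balls in $\Gamma$ have bounded cardinality, the pointed spaces $(Z,x)$ converge to a discrete space each time. We keep the same letters for all limit objects.

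Call a candidate \emph{exact} if, in the double limit taken at the base point of its plane at $x$, the base points depend in a $1$-Lipschitz way on $y\in Z$ and the planes are parallel flats, all equal in case (a). An exact candidate serves $x$ at almost all stages. Indeed, only boundedly many points $y$ are involved, the exponential maps converge uniformly on compact sets, and (F1)--(F3) allow an error $1/m$. So we reach a contradiction by finding an exact candidate.

Fix $k$ and let $m'\to\infty$, with base point $u(x)$. In the limit space $X_k$ the map $u$ is $1$-Lipschitz and the $|\theta_y|$ are parallel $j$-flats. Let $\R^j\times Y_k$ be the union of all flats parallel to them, and write $u(y)=(\sigma(y),v_0(y))$. A point $p$ of this product lies in a flat strip together with $|\theta_y|$. As $\log_p$ is isometric on the strip, $Q_y(p)$ is the orthogonal projection of $T_p$ onto the $\R^j$ direction.

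By induction on $i$, there are points $v_i(y)\in Y_k$ such that
$$u_i(y)=(\sigma(y),v_i(y)),\qquad|\theta^i_y|=\R^j\times\{v_i(y)\},\qquad q^i_{yz}=(\sigma(y),v_i(z)).$$
For the inductive step, note that $u_i(y)$ and all the $q^i_{yz}$ lie in the closed convex set $\{\sigma(y)\}\times Y_k$. Projection to this set does not increase the function minimized by $u_{i+1}(y)$, so $u_{i+1}(y)$ lies in it too.

Restricting to this slice, we regard $\beta^i_y$ as the function
$$\sum_z\mu^i_y(z)\sqrt{1+d(\cdot,v_i(z))^2}$$
on $Y_k$. By \eqref{slow}, $\mathrm{Lip}(\beta^i_y-\beta^i_z)\le d(y,z)/(kT_i)$. So \eqref{J1} gives
$$d(v_{i+1}(y),v_{i+1}(z))\le d(v_i(y),v_i(z))+d(y,z)/k.$$
Hence all the maps $u_i$ and $v_i$ are Lipschitz with constant $1+(n+1)/k\le2$. By convexity of the distance, so are the midpoint maps in (b). The Lipschitz requirement for exactness therefore holds for every candidate.

Now let $k\to\infty$. Suppose first that $d(v_i(x),v_{i+1}(x))\to\infty$ for some $i$. Then $j<n$. Take the limit at the midpoint of $u_i(x)$ and $u_{i+1}(x)$. The segments from $v_i(y)$ to $v_{i+1}(y)$ converge to parallel lines $\ell_y$, and the planes of candidate (b) converge to the flats $\R^j\times\ell_y$. This candidate is exact.

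\head{The bounded case}

We may now assume that $d(v_i(x),v_{i+1}(x))\le\Delta$ for all $i$ and almost all $k$. Identify $Y_k$ with the slice through $u(x)$, and put
$$C_i=\bigl\{q\in Y_k:\ \beta^i_x(q)\le\beta^i_x(v_{i+1}(x))+(2\Delta+10)/k\bigr\}.$$

\begin{Le}\label{stay}
If $i<l\le n+1$ and $d(x,y)\le r_l$, then $v_l(y)\in C_i$.
\end{Le}

\begin{proof}
Let $l=i+1$ and $r=r_{i+1}$. Then $d(v_{i+1}(y),v_{i+1}(x))\le2r$ and $d(v_i(y),v_{i+1}(y))\le\Delta+4r$. By \eqref{J2},
$$\beta^i_y(v_{i+1}(y))-\beta^i_y(v_{i+1}(x))\le2r(\Delta+4r)/T_i\le(2\Delta+8)/k.$$
Replacing $\beta^i_y$ by $\beta^i_x$ changes the left side by at most $2r^2/(kT_i)\le2/k$.

Assume the claim for some $l\le n$, and let $d(x,y)\le r_{l+1}$. Then $y$ and the support of $\mu^l_y$ lie in $\bar B(x,r_l)$, so $v_l$ maps them into the closed convex set $C_i$. The projection argument used above gives $v_{l+1}(y)\in C_i$.
\end{proof}

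Let $X\supset\R^j\times Y$ be the limit of $X_k\supset\R^j\times Y_k$ at the base point $u(x)$. Put $p=v_{n+1}(x)$. Let $\beta^i$ be the limit of the functions $\beta^i_x-\beta^i_x(p)$, taken on all of $X_k$. Since $T_i\to\infty$, inequality \eqref{J2} shows that $v_{i+1}(x)$ minimizes $\beta^i$ on $X$. Put
$$Y^{(l)}=\{q\in Y:\ q\text{ minimizes each of }\beta^0,\dots,\beta^{l-1}\text{ on }X\}.$$
These are nested closed convex sets. As $r_{n+1}=k\to\infty$, Lemma \ref{stay} shows that $Y^{(n+1)}$ contains $v_{n+1}(y)$ for every $y\in Z$. In particular it contains $p$.

Compactify $T_p$ by a sphere at infinity, whose points we identify with unit vectors. Push $\mu^l_x$ forward by $z\mapsto\log_pv_l(z)$, and let $\nu_l$ be the weak limit of these measures on the compactification. Denote its support by $S_l$. For $\zeta\in T_p$ put
$$b_\zeta=\sqrt{1+d(\cdot,\exp_p\zeta)^2}-\sqrt{1+|\zeta|^2}.$$
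For $\zeta$ at infinity, let $b_\zeta$ be the Busemann function of the ray $\gamma_\zeta(t)=\exp_p(t\zeta)$, normalized to vanish at $p$. Normalized distance functions approximate Busemann functions at a rate which is uniform over all CAT(0) spaces \cite[II.8]{BH}. Hence $b_\zeta$ is continuous in $\zeta$, and the corresponding functions $b_{\zeta_k}$ on $X_k$ converge to $b_\zeta$ whenever $\zeta_k\to\zeta$. It follows that
$$\beta^l=\int b_\zeta\,d\nu_l(\zeta).$$
Each $b_\zeta$ is convex, and $\beta^l$ is constant on $Y^{(l+1)}$. Therefore
\begin{equation}\label{aff}
b_\zeta\text{ is affine on }Y^{(l+1)}\text{ for every }\zeta\in S_l.
\end{equation}
For $\zeta\in T_p$ the function $b_\zeta$ is strictly convex, by comparison with the Euclidean plane. So if some $S_l$ meets $T_p$, then $Y^{(n+1)}=\{p\}$. In that case all the flats $|\theta^{n+1}_y|$ coincide and candidate (a) is exact.

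Assume from now on that every $S_l$ lies at infinity, and let $E_l\subset T_p$ be its linear span. The derivative of $b_\zeta(\exp_ptw)$ at $t=0^+$ is $-\langle\zeta,w\rangle$. Since $p$ minimizes $\beta^l$ on $X$, we get $\int\zeta\,d\nu_l=0$. A linear function which is nonnegative on $S_l$ thus vanishes on $S_l$. Consequently
\begin{equation}\label{cone}
\text{the closed convex cone generated by }S_l\text{ is }E_l.
\end{equation}
For $\zeta\in S_l$, the ray $\gamma_\zeta$ is a limit of segments from $p$ to points $v_l(z)$ with $d(x,z)\le R_l$. By Lemma \ref{stay} these segments lie in $C_i$ for all $i<l$. Hence $\gamma_\zeta\subset Y^{(l)}$.

The $n+1$ spaces $E_0,\dots,E_n$ are nonzero and $\dim T_p=n$. So there is $l$ with
$$E:=E_l\subset E_0+\dots+E_{l-1}.$$
For $i<l$ and $\zeta\in S_i$, the function $b_\zeta$ is affine on $Y^{(l)}$ by \eqref{aff}, so it equals $-\langle\zeta,\log_p(\cdot)\rangle$ there. Let $\pi:Y^{(l)}\to E$ be $\log_p$ followed by the orthogonal projection to $E$. We conclude that $\pi$ is affine and $1$-Lipschitz.

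\begin{Le}\label{AB}
For each $q\in Y^{(l)}$, the rays from $q$ asymptotic to the rays $\gamma_\zeta$, $\zeta\in S_l$, span a flat $F_q\subset Y^{(l)}$ of dimension $\dim E$. These flats are parallel.
\end{Le}

\begin{proof}
Put $\pi_q=\pi-\pi(q)$ and $F_q=\{y\in Y^{(l)}:|\pi_q(y)|=d(q,y)\}$. Let $y,y'\in F_q$ have midpoint $z$. The parallelogram law and the CAT(0) inequality give
\begin{align*}
\tfrac12d(q,y)^2+\tfrac12d(q,y')^2-\tfrac14|\pi(y)-\pi(y')|^2&=|\pi_q(z)|^2\le d(q,z)^2\\
&\le\tfrac12d(q,y)^2+\tfrac12d(q,y')^2-\tfrac14d(y,y')^2.
\end{align*}
Since $\pi$ is $1$-Lipschitz, equality holds throughout. So $F_q$ is closed and convex, and $\pi_q$ is isometric on it.

For $\zeta\in S_l$, the ray $\gamma$ from $q$ asymptotic to $\gamma_\zeta$ lies in $Y^{(l)}$. The path $\pi_q(\gamma(t))$ is affine and stays at bounded distance from $t\zeta$, so it equals $t\zeta$. Thus $\gamma\subset F_q$, and $\pi_q(F_q)=E$ by \eqref{cone}.

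Let $\iota_q:E\to F_q$ be the inverse isometry. The set of $w\in E$ with $d(\iota_q(w),\iota_p(w))\le d(q,p)$ is closed and convex, and it contains the rays through $S_l$. By \eqref{cone} it is $E$. So $F_q$ is parallel to $F_p$.
\end{proof}

Consider candidate (c) with this $l$ and $j'=j+\dim E$. We have $j'\le n$, since $\R^j\times F_p$ is a flat in $X$. Fix $y\in Z$ and put $q=v_{n+1}(y)$. By \eqref{slow}, $\|\mu^l_y-\mu^l_x\|\to0$. So the operator in (c) at $y$ converges to
$$Q_y(u_{n+1}(y))+\int\zeta_y\otimes\zeta_y\,d\nu_l(\zeta),$$
where $\zeta_y$ is the initial vector of the ray from $u_{n+1}(y)$ asymptotic to $\gamma_\zeta$. By Lemma \ref{AB}, the range of this operator is the tangent space of the $j'$-flat $\R^j\times F_q$. The planes of the candidate therefore converge to these parallel flats, and the candidate is exact. This completes the proof of Proposition \ref{flat}. \qed

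\section{$H$ has finite asymptotic dimension}\label{s7}

We show that a set carrying a tight field is thin. For this we choose a sparse net along each plane by a rule which gives only boundedly many answers on nearly equal planes.

\begin{Le}\label{gp}
For all $j$ and $R$ there are $\delta>0$ and numbers $t_a\in[1,2]$, $a\in\Gamma$, with the following property. For every $j$-plane $\theta=(p,W)$, at most $n^2$ points $a\in\Gamma\cap\bar B(p,R)$ satisfy $\bigl|d(a,|\theta|)-t_a\bigr|<\delta$.
\end{Le}

\begin{proof}
Choose the $t_a$ independently and uniformly in $[1,2]$. For $b\in\Gamma$, let $\mathcal E_b$ be the event that, for some $\theta$ based in $\bar B(b,1)$, the inequality holds for $n^2+1$ points $a\in\Gamma\cap\bar B(b,R+1)$.

Radial parallel transport from $b$ parametrizes the orthonormal frames over $\bar B(b,1)$, and hence these planes, by the product of the unit ball of $\R^n$ and $O(n)$. This space has dimension $\le n^2$. Since $|K|\le1$, the Jacobi equation shows that $d(a,|\theta|)$ is a Lipschitz function of the parameter, with constant depending only on $n$ and $R$. So $\mathcal E_b$ implies that one of $O(\delta^{-n^2})$ fixed planes satisfies $n^2+1$ of the inequalities with $2\delta$ in place of $\delta$. The probability of $\mathcal E_b$ is therefore $O(\delta)$, uniformly in $b$.

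Each $\mathcal E_b$ shares variables with boundedly many of the others. For small $\delta$, the Lov\'asz local lemma \cite{EL} shows that any finite number of these events can be avoided. They are open subsets of the compact space $[1,2]^\Gamma$, so all of them can be avoided.
\end{proof}

\begin{Le}\label{tight}
Let $\kappa=2^{n^2}15^n$. For each $s\ge10$ there is $m$ such that every $Z\subset\Gamma$ carrying a tight field of quality $m$ is $(s,\kappa)$-thin.
\end{Le}

\begin{proof}
We may fix the dimension $j$ of the field. Color $\Gamma$ with colors $1,\dots,q$ so that distinct points at distance $\le s$ have different colors. Put $R=(q+2)s+2$, and let $\delta$ and $t_a$ be given by Lemma \ref{gp}. Take $m>\max\{1/\delta,\,2(R+s+1)\}$.

For a $j$-plane $\theta$ let $\Gamma(\theta)=\{a\in\Gamma:d(a,|\theta|)<t_a\}$. Go through the colors in order, and select a point of $\Gamma(\theta)$ whenever no previously selected point lies within distance $s$ of it. The selected set $\Sigma(\theta)$ is $s$-separated, and each point of $\Gamma(\theta)$ is within $s$ of it. Whether $a$ is selected depends only on $\Gamma(\theta)\cap\bar B(a,qs)$.

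Let $\theta_y=(u(y),W_y)$ be a tight field of quality $m$ on $Z$. Some point of $\Gamma$ is at distance $<1$ from $u(y)$, and it belongs to $\Gamma(\theta_y)$. So we can choose $c(y)\in\Sigma(\theta_y)$ within $s+1$ of $u(y)$. The map $c$ has bounded displacement. Fix $x\in Z$ and let $y$ range over $Z\cap\bar B(x,s)$. By (F1), $c(y)$ belongs to
$$\Sigma_y=\Sigma(\theta_y)\cap\bar B(u(x),2s+2).$$
The set $\Sigma_y$ is determined by $\Gamma(\theta_y)\cap\bar B(u(x),R)$. For $a$ in this last ball, the points of $|\theta_x|$ and $|\theta_y|$ nearest to $a$ are within $m$ of the respective base points. Tightness then gives $\bigl|d(a,|\theta_x|)-d(a,|\theta_y|)\bigr|\le1/m<\delta$. Hence, within this ball, $\Gamma(\theta_y)$ can differ from $\Gamma(\theta_x)$ only at the exceptional points of Lemma \ref{gp} for $\theta_x$. So there are at most $2^{n^2}$ different sets $\Sigma_y$.

Each point of $\Sigma_y$ is within $2$ of a point $\exp_{u(y)}w$ with $w\in W_y$ and $|w|\le3s+5$. By (F2), the vectors $w$ belonging to distinct points are at distance $\ge s-5\ge s/2$. Comparing volumes in $W_y$ shows that $\Sigma_y$ has at most $15^n$ points. Thus $c$ takes at most $\kappa$ values on $Z\cap\bar B(x,s)$.
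\end{proof}

\head{Proof of Proposition \ref{asdim}}

Put $\kappa_j=(n+2)^{2(n+1-j)}\kappa$ and fix $s\ge10$. By Proposition \ref{flat}, Lemma \ref{tight} and downward induction on $j$, every subset of $\Gamma$ which carries a $j$-field of sufficiently high quality is $(s,\kappa_j)$-thin. The planes $\theta_x=(x,\{0\})$ form a $0$-field on $\Gamma$ of every quality. Hence $\Gamma$ is $(s,\kappa_0)$-thin for all $s$. So $\Gamma$ has finite asymptotic dimension, and so does $H$. \qed

\head{Proof of Theorem \ref{had}}

After rescaling, both manifolds satisfy $-1\le K\le0$. Their injectivity radius is infinite, so they have bounded geometry. Their balls are convex, so they are uniformly contractible. By Proposition \ref{asdim}, Theorem \ref{main} applies. \qed

\head{Proof of Corollary \ref{cor}}

A contractible Riemannian manifold with a cocompact isometry group is uniformly contractible and has bounded geometry. In (a), the manifolds are quasiisometric to the fundamental groups, so they have finite asymptotic dimension. In (b), they are quotients of connected Lie groups by maximal compact subgroups, and these have finite asymptotic dimension \cite{CG}. So Theorem \ref{main} applies.

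Hyperbolic groups have finite asymptotic dimension \cite{BD}. The boundaries in (a) are connected, so a quasisymmetric homeomorphism between them is power quasisymmetric. It is therefore induced by a quasiisometry \cite{BS}. A bilipschitz homeomorphism at finite distance from this quasiisometry has the same boundary map. \qed

\section{Open questions}\label{s8}

The inequality $n\ge5$ was used only through Theorem \ref{gty} and, in the weaker form $n\ne4$, through Theorem \ref{sul}. Both enter only in Proposition \ref{ext}. So a positive answer to the next question would settle the remaining cases of Xie's two questions in dimensions $\ge2$.

\begin{question}
Does Proposition \ref{ext} hold for Hadamard manifolds of dimensions $2$ and $3$ with curvature bounded below?
\end{question}

In dimension $4$, Theorem \ref{sul} is false \cite{DS}.

\begin{question}
Are there two quasiisometric Hadamard $4$-manifolds with curvature bounded below which are not bilipschitz homeomorphic?
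\end{question}

Finite asymptotic dimension was used twice: in Theorem \ref{gty}, and to bound the number of steps in Section \ref{s4}. The first use needs only finite decomposition complexity.

\begin{question}
Does Theorem \ref{main} hold for manifolds of finite decomposition complexity? Does it hold for all uniformly contractible manifolds of bounded geometry and dimension $\ge5$?
\end{question}

\end{document}
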